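\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{propo}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defi}[theorem]{Definition}
\newcommand{\proof}{\noindent{\em Proof.\ }}
\newcommand{\eproof}{\hspace*{\fill}$\blacksquare$\medskip}
\newcommand{\C}{\mathbb{C}}
\newcommand{\hC}{\hat{\mathbb{C}}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\uD}{\mathbb{D}}
\newcommand{\uH}{\mathbb{H}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\p}{\partial}
\newcommand{\bra}{\langle}
\newcommand{\ket}{\rangle}
\newcommand{\Res}{\mathop{\rm Res}\nolimits}

\begin{document}

\begin{center}
{\Large\bf Reflection positivity of conformal loop ensembles\\[1mm] and the unitary series of central charges}
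\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip

\noindent We determine which conformal loop ensembles (CLE) are reflection positive in the sense of Osterwalder and Schrader. For $8/3<\kappa<8$, the whole-plane CLE$_\kappa$ is reflection positive if and only if its central charge is $1$ or $1-6/(m(m+1))$ for an integer $m\geq2$. The list of Friedan, Qiu and Shenker is therefore singled out by a property of the random loops themselves. Necessity is proved in the continuum. We let the stress-energy tensor act on sums over loops by conformal derivatives, and its Ward identities show that the reflection form contains the Shapovalov form of the Virasoro vacuum. For sufficiency in the dense regime, we combine a height model with the scaling limit of the random-cluster model, which we take from a recent preprint. The dilute regime is then reached through a coupling in which the simple loops are a local function of the dense loops and their heights.

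\tableofcontents

\section{Introduction}

A Euclidean field theory describes a quantum system when it is reflection positive \cite{OS}. This means that every observable living on one side of a mirror has a non-negative correlation with its own image. That correlation is then the squared norm of a state.

In two-dimensional conformal field theory (CFT) the condition is very restrictive. Friedan, Qiu and Shenker \cite{FQS} showed that a central charge $c<1$ is compatible with positive norms only if
\begin{equation}\label{series}
c=1-\frac{6}{m(m+1)},\qquad m=2,3,4,\ldots,
\end{equation}
and Goddard, Kent and Olive \cite{GKO} showed that these values occur. They are the central charges attributed to the height models of Andrews, Baxter and Forrester \cite{ABF,Huse}.

Conformal loop ensembles (CLE) \cite{Sh,ShW} describe critical systems by random loops. There is one for each $\kappa\in(8/3,8)$, with central charge
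\begin{equation}\label{charge}
c=1-\frac{3(4-\kappa)^2}{2\kappa}.
\end{equation}
Nothing in their construction distinguishes the values (\ref{series}). The question we settle is which of these probability measures are reflection positive.

Some cases are inherited from a classical model with this property: the Ising model ($\kappa=3,\,16/3$), the free field ($\kappa=4$) and percolation ($\kappa=6$). To our knowledge, reflection positivity had not been established for any other $\kappa<4$, nor disproved for any $\kappa$. The closest continuum results are those of Baverez and Jego \cite{BJ} and of Gordina, Qian and Wang \cite{GQW}. They represent the Virasoro algebra on functions of one SLE loop, and find an invariant Hermitian form which exchanges the two sides of that loop. Their form is indefinite for every $\kappa$, so it does not detect (\ref{series}). We use their operators and their variational formula, but our form pairs two different loops of a CLE. On the lattice, the relation between loops and heights is due to Pasquier \cite{Pa}, and Cardy \cite{Ca} discussed its meaning for SLE.

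Our starting point is Doyon's approach to the stress-energy tensor of CLE \cite{Do}, which extends \cite{DRC}. There, an insertion of the tensor is a derivative along a conformal map that is singular at the point of insertion. Doyon also observes that, by nesting, the insertion can be evaluated inside a loop surrounding the point, where it reduces to a Schwarzian derivative. We apply these two ideas to observables that carry their own surrounding loop. The insertion then becomes an operation on observables, which can be repeated without any renormalisation and tested against a reflection. The differentiability assumption of \cite{Do} is not needed.

The main result is theorem \ref{main}. Its two halves are theorem \ref{necessary} (necessity) and theorems \ref{dense} and \ref{dilute} (sufficiency). Sufficiency uses, as a black box, the convergence of random-cluster loops to CLE stated in the 2026 preprints \cite{OAI}. Necessity does not depend on it.

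Section 2 states the known results that we use, and section 3 the main theorem. Section 4 derives the Ward identities and proves necessity. Sections 5 and 6 prove sufficiency for $\kappa\geq4$ and $\kappa<4$ respectively. Section 7 contains some comments and open questions.

\section{Preliminaries}

\subsection{Conformal loop ensembles}

Loops are unoriented and are taken up to reparametrisation. Those of CLE$_\kappa$ are simple and disjoint for $\kappa\leq4$. For $\kappa>4$ they touch themselves and each other without crossing. A {\em bubble} of a loop is a component of its complement around which it winds. The nested CLE in a simply connected domain is obtained from the non-nested one by sampling an independent copy in each bubble, and iterating. Its law is invariant under conformal and anticonformal maps. The whole-plane CLE$_\kappa$, denoted $\Gamma$, is the local limit of the nested CLE in domains whose inradius about $0$ tends to infinity \cite{MWW,KW}. It has the following properties.

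\begin{itemize}
\item[(C1)] Its law is invariant under M\"obius maps and complex conjugation \cite{KW,GMQ}. For each $\epsilon>0$, only finitely many loops have spherical diameter larger than $\epsilon$.
\item[(C2)] The bubbles containing $0$ form a decreasing sequence indexed by $\Z$. Suppose one of them is chosen by a stopping rule, reading the sequence from the outside. Given the loops read so far, the loops inside it form a nested CLE.
\item[(C3)] Let $o(\gamma)$ be the boundary of the unbounded component of $\C\setminus\gamma$. Let $\nu$ be the intensity measure of the curves $o(\gamma)$, $\gamma\in\Gamma$. Then $\nu$ is a positive multiple of Zhan's SLE loop measure \cite{Zh} with parameter $\min(\kappa,16/\kappa)$ \cite[theorems 1.1 and 1.2]{ACSW}. In particular, the $o(\gamma)$ are Jordan curves.
\end{itemize}
Note that (\ref{charge}) is unchanged under $\kappa\mapsto16/\kappa$.

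\subsection{Conformal derivatives}\label{ssder}

Let $\cJ$ be the set of Jordan curves separating $0$ from $\infty$. For $\eta\in\cJ$, let
\[
f_\eta(z)=rz\Big(1+\sum_{k\geq1}a_kz^k\Big),\qquad g_\eta(z)=Rz\Big(1+\sum_{k\geq1}b_kz^{-k}\Big),\qquad r,R>0,
\]
be the conformal maps from the unit disk $\uD$ onto the interior of $\eta$, and from $\hC\setminus\overline\uD$ onto its exterior ${\rm ext}(\eta)$. Each $a_k$ and $b_k$ is bounded, and $\eta\subset\{r/4\leq|z|\leq4R\}$. The measure $\nu$ is scale invariant, and for some $C_0\in(0,\infty)$ and all intervals $I$ we have \cite{ACSW,BJ}
\begin{equation}\label{C0}
\nu\{\eta\in\cJ:\log r\in I\}=C_0|I|.
\end{equation}

A {\em test function} is a smooth complex function of $r$, $R$ and finitely many $a_k,b_k$, which vanishes unless $(r,R)$ lies in a compact subset of $(0,\infty)\times(0,1/4)$. It is bounded, and is supported on curves contained in $\uD$. We extend it by $0$ outside $\cJ$.

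For a Laurent polynomial vector field $v$ with flow $\phi_t$, put $D_vu(\eta)=\frac{d}{dt}u(\phi_t\eta)|_{t=0}$. The holomorphic conformal derivatives are
\[
\cL_k=\tfrac12\,(D_{v_k}-iD_{iv_k}),\qquad v_k=-z^{k+1}\p_z,\quad k\in\Z.
\]
We write $S_\eta$ for the Schwarzian derivative of $f_\eta^{-1}$, a holomorphic function in the interior of $\eta$. We need two facts.

\begin{itemize}
\item[(D1)] The derivative of a coordinate $r,R,a_k,b_k$ along such a flow exists, and is a polynomial in the coordinates, their conjugates, $1/r$ and $1/R$. Hence the $\cL_k$ preserve the space of test functions. They satisfy
\[
[\cL_j,\cL_k]=(j-k)\cL_{j+k}.
\]
For the interior coordinates this is in \cite[theorem 1.4]{BJ} and \cite{GQW}, and goes back to \cite{DS}. The exterior coordinates are treated by inversion.
\item[(D2)] Let $v$ be a complex multiple of $v_{-k}$ with $k\geq0$. Let $H$ be a $\nu$-integrable function on $\cJ$, supported on curves that avoid a fixed disk around $0$. For small real $t$,
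\begin{equation}\label{change}
\begin{aligned}
\int H(\eta)\,\nu(d\eta)&=\int H(\phi_t\eta)\,J_t(\eta)\,\nu(d\eta),\\
\log J_t(\eta)&=-\frac c6\int_0^t{\rm Re}\,\Res_0\big(v\,S_{\phi_\tau\eta}\big)\,d\tau .
\end{aligned}
\end{equation}
This is the restriction covariance of the SLE loop measure \cite{Zh}, combined with the variational formula for the Brownian loop measure \cite[sections 2.2 and 3]{GQW}; see also \cite{BJ}.
\end{itemize}

\subsection{Conformal field theory}

The Virasoro algebra with central charge $c$ has the relations
\begin{equation}\label{vir}
[L_j,L_k]=(j-k)L_{j+k}+\frac c{12}(j^3-j)\,\delta_{j+k,0}.
\end{equation}
The Verma module $M(c,0)$ is generated by a vector $\Omega$ with $L_k\Omega=0$ for $k\geq0$. Its Shapovalov form is the Hermitian form for which $\Omega$ has norm 1 and $L_k$ is adjoint to $L_{-k}$. The theorem of \cite{FQS} gives the following.

\begin{itemize}
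\item[(V)] If the Shapovalov form of $M(c,0)$ is positive semi-definite, then either $c\geq1$ or $c$ is one of the numbers (\ref{series}).
\end{itemize}

\subsection{Random-cluster loops}\label{ssFK}

Divide the sites of $\Z^2$ into even and odd ones, and call a unit square a {\em tile}. In each tile one diagonal is open, either the even one or the odd one. We draw a quarter circle of radius $1/2$ around each of the other two corners. These arcs join up into loops, which separate even clusters from odd clusters.

Fix the even diagonal in all tiles outside $\Lambda_N=[-N,N]^2$, and give a weight $n$ to each loop that enters $\Lambda_N$. This is the critical random-cluster model with $q=n^2$ and wired boundary conditions. For $1\leq n\leq2$ it has a limit as $N\to\infty$, in which all clusters are finite \cite{DST}. The scaling limit is as follows \cite{OAI}.

\begin{itemize}
\item[(F)] Let $1\leq n\leq2$, and let $\kappa\in[4,6]$ be given by $n=-2\cos(4\pi/\kappa)$. As the mesh tends to $0$, the full collection of loops of the infinite-volume model converges in law to the whole-plane CLE$_\kappa$. In this convergence the macroscopic loops are matched one to one, and matched loops are uniformly close as curves in the spherical metric.
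\end{itemize}

\subsection{Boundary conformal loop ensembles}\label{ssBCLE}

Let $8/3<\kappa<4$ and $\kappa'=16/\kappa$. Miller, Sheffield and Werner \cite{MSW1} define conformally invariant, locally finite families of boundary-touching loops in a Jordan domain $D$. They are denoted BCLE$_\kappa(\rho)$, for $-2\leq\rho\leq\kappa-4$, and BCLE$_{\kappa'}(\rho')$, for $\kappa'/2-4<\rho'<\kappa'/2-2$.

Each can be described by its {\em true} loops or by its {\em false} loops. In the non-degenerate cases both families have the same trace in $D$. The components of the complement are Jordan domains, which we call {\em regions}. A region is true or false according to the kind of loop of which it is a bubble. Exchanging the words true and false replaces $\rho$ by $\kappa-6-\rho$, and $\rho'$ by $\kappa'-6-\rho'$. In the degenerate cases $\rho=-2$ and $\rho=\kappa-4$, the only region is $D$, and it is true and false respectively.

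A loop of BCLE$_{\kappa'}$ or CLE$_{\kappa'}$ that meets $\p D$ meets it in an infinite set which contains no arc. We use the duality theorems of \cite[section 7]{MSW1}, with the probabilities computed in \cite{MSW2}.

\begin{itemize}
\item[(B1)] Sample a BCLE$_\kappa(\rho)$ in $D$. In each true region sample a BCLE$_{\kappa'}(-\kappa'(\rho+2)/4)$ and mark its true loops $+$. In each false region sample a BCLE$_{\kappa'}(\kappa'-4+\kappa'\rho/4)$ and mark its true loops $-$. Start again in the false regions of these BCLE$_{\kappa'}$, and iterate. The marked loops form a non-nested CLE$_{\kappa'}$. Given the loops, the marks are independent, with
\begin{equation}\label{marks}
P(+):P(-)=\sin\frac{\pi(\kappa-4-\rho)}2:\sin\frac{\pi(\rho+2)}2 .
\end{equation}
\item[(B2)] Let $\kappa'-6\leq\rho'\leq0$, and sample a BCLE$_{\kappa'}(\rho')$ in $D$. In each true region sample a BCLE$_\kappa(-\kappa(\rho'+2)/4)$, and in each false region a BCLE$_\kappa(\kappa-4+\kappa\rho'/4)$. Keep the true loops of these BCLE$_\kappa$, start again in their false regions, and iterate. The loops kept form a non-nested CLE$_\kappa$.
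\item[(B3)] In (B1), suppose $-2<\rho<\kappa-4$. Group loops with equal marks into clusters, using finite chains of intersecting loops. Each true (false) loop of the first BCLE$_\kappa$ is the outer boundary of the closure of a $+$ ($-$) cluster, one of whose loops meets $\p D$. See also \cite{KSL}.
\end{itemize}

\section{Overview of results}

Let $\theta$ be the reflection in a circle of $\hC$, and $B$ one of the two open disks bounded by this circle. Write $\Gamma_B$ for the set of loops of $\Gamma$ contained in $B$.

\begin{defi}
CLE$_\kappa$ is reflection positive if, for every bounded measurable complex function $F$,
\begin{equation}\label{RP}
\E\Big[F(\Gamma_B)\,\overline{F\big((\theta\Gamma)_B\big)}\Big]\geq0 .
\end{equation}
\end{defi}
By (C1), the choice of $B$ does not matter.

\begin{theorem}\label{main}
Let $8/3<\kappa<8$. The whole-plane CLE$_\kappa$ is reflection positive if and only if
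\begin{equation}\label{list}
\kappa\in\Big\{\frac{4m}{m+1}:m\geq3\Big\}\cup\{4\}\cup\Big\{\frac{4(m+1)}m:m\geq2\Big\},
\end{equation}
where $m$ runs over integers. Equivalently, its central charge is $1$ or one of the numbers (\ref{series}).
\end{theorem}
The two descriptions agree because $4m/(m+1)$ and $4(m+1)/m$ are the two solutions of (\ref{charge}) when $c$ is given by (\ref{series}).

For necessity we use only observables that are sums over single loops. On these we define operators $L_k$, each the sum of a conformal derivative and a Schwarzian term. The Ward identity says that $L_k$ and $L_{-k}$ are adjoint for the form in (\ref{RP}). An observable carried by very small loops behaves like the vacuum $\Omega$, so the form in (\ref{RP}) reproduces the Shapovalov form.

For sufficiency when $\kappa\geq4$, we put heights between the loops. On the lattice this makes the weights local, and reflection positivity follows by conditioning on the mirror. It survives in the scaling limit, heights included.

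No scaling limit is available in general for $\kappa<4$. Instead we show that, at the values (\ref{list}), the constructions (B1) and (B2) are two readings of a single random process. The loops of CLE$_\kappa$ are then the outer boundaries of clusters of CLE$_{16/\kappa}$ loops with equal heights. This description is local, so it transfers reflection positivity.

\section{The stress-energy tensor and the reflection form}

In this section $8/3<\kappa<8$ is arbitrary, $B=\uD$ and $\theta(z)=1/\bar z$.

\subsection{Sums over loops}

For a test function $u$, put
\[
X[u](\Gamma)=\sum_{\gamma\in\Gamma}u(o(\gamma)).
\]
This depends only on $\Gamma_\uD$, and its mean is $\nu(u):=\int u\,d\nu$. We define the {\em reflection form}
\[
\bra u,w\ket=\E\Big[X[u](\Gamma)\,\overline{X[w](\theta\Gamma)}\Big].
\]
Lemma \ref{bound} shows that it is finite. It is Hermitian by (C1).

For $\eta\in\cJ$, take a nested CLE in ${\rm ext}(\eta)$. Let $\nu_\eta$ be the intensity measure of those curves $\theta\,o(\theta\gamma')$ that belong to $\cJ$, as $\gamma'$ runs over its loops. These curves are the sides of the loops $\gamma'$ that face $\eta$.

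\begin{lemma}\label{palm}
For test functions $u$ and $w$,
\begin{equation}\label{form}
\bra u,w\ket=\int\nu(d\eta)\,u(\eta)\int\nu_\eta(d\eta')\,\overline{w(\theta\eta')}.
\end{equation}
\end{lemma}
\proof Fix $x\in\C$, and apply a M\"obius map sending $x$ to $\infty$ and $\infty$ to $0$. The loops that wind around $x$ become the loops that wind around $0$. The unbounded component of the complement of such a loop becomes its bubble containing $0$.

By (C1) and (C2), in the expectation of a sum over the loops $\gamma$ winding around $x$, we may therefore replace the loops in ${\rm ext}(o(\gamma))$ by an independent nested CLE in that domain. Every loop winds around a rational point. Classifying the loops by the first such point in a fixed enumeration, we see that the replacement is valid for sums over all loops.

If $\gamma$ contributes to $X[u](\Gamma)$ and $\gamma'$ to $X[w](\theta\Gamma)$, then $\gamma\subset\uD$ and $\gamma'\subset\theta\uD\subset{\rm ext}(o(\gamma))$. This gives (\ref{form}) for non-negative functions. The general case follows from the next lemma. \eproof

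For $s\geq0$, let $u_s(\eta)=u(e^s\eta)$. This is again a test function, carried by smaller curves.

\begin{lemma}\label{bound}
There is a constant $C$ such that, for all $\eta\in\cJ$ and all intervals $I$,
\[
\nu_\eta\{\eta':\log r(\theta\eta')\in I\}\leq C(1+|I|).
\]
Consequently (\ref{form}) converges absolutely, and $\sup_{s\geq0}|\bra u_s,w_s\ket|<\infty$.
\end{lemma}
\proof Let $\mu(I)$ be the expected number of loops $\gamma$ of a nested CLE in $\uD$ such that $o(\gamma)\in\cJ$ and $-\log r(o(\gamma))\in I$. In any other simply connected domain containing $0$, the corresponding measure is a translate of $\mu$, by conformal invariance. This applies to $\theta\,{\rm ext}(\eta)$. So it is enough to bound $\mu([x,x+1])$ uniformly in $x$.

In $\Gamma$, take the first bubble around $0$ with conformal radius at most $1$, and call this radius $e^{-Y}$. By (C2) and (\ref{C0}), $\E\,\mu(I-Y)\leq C_0|I|$. Choose $M$ with $P(Y\leq M)\geq1/2$, and take $I=[x,x+1+M]$. On the event $Y\leq M$ the interval $I-Y$ contains $[x,x+1]$. Hence $\mu([x,x+1])\leq2C_0(M+1)$.

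For the last statement, note that $\nu(|u_s|)=\nu(|u|)<\infty$. Moreover, on the support of $w_s$ the variable $\log r$ ranges over an interval whose length does not depend on $s$. \eproof

\subsection{The modes of the stress-energy tensor}

Inside a loop $\eta$, the one-point function of the stress-energy tensor is $(c/12)S_\eta$ (compare \cite{Do}). Adding its modes to the conformal derivatives gives the operators of \cite{BJ,GQW}.

\begin{defi}
For $k\in\Z$ and a test function $u$, let
\[
L_ku=\cL_ku+\frac c{12}\,\sigma_ku,\qquad\sigma_k(\eta)=\Res_0\big(z^{k+1}S_\eta(z)\big).
\]
\end{defi}
The function $\sigma_k$ is a polynomial in $1/r$ and the $a_j$, so $L_k$ preserves test functions. It vanishes for $k\geq-1$. Changing variables by a dilation gives
\begin{equation}\label{scaling}
L_k(u_s)=e^{-ks}(L_ku)_s .
\end{equation}
If $u$ is invariant under rotations, then so is $L_0u$, and
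\begin{equation}\label{L0}
\p_su_s=-2L_0u_s .
\end{equation}

We need only part of the commutation relations, and we include the short calculation.

\begin{propo}\label{comm}
The relations (\ref{vir}) hold on test functions for all $j\geq0$ and $k\in\Z$.
\end{propo}
\proof Let $v$ be a complex multiple of $v_j$. For small $t$ its flow is conformal on a disk containing $\eta$, and fixes $0$. So $f_\eta^{-1}\circ\phi_t^{-1}$ maps the interior of $\phi_t\eta$ conformally onto $\uD$. The chain rule for the Schwarzian derivative gives
\[
D_vS_\eta=-(v'''+2v'S_\eta+vS_\eta').
\]
This is complex linear in $v$. Hence
\[
\cL_jS_\eta=(j^3-j)z^{j-2}+2(j+1)z^jS_\eta+z^{j+1}S_\eta' .
\]
Multiplying by $z^{k+1}$ and taking the residue, we find $\cL_j\sigma_k=(j^3-j)\delta_{j+k,0}+(j-k)\sigma_{j+k}$. Since $\sigma_j=0$, (D1) gives $[L_j,L_k]=(j-k)\cL_{j+k}+\frac c{12}\cL_j\sigma_k$, which is (\ref{vir}). \eproof

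\subsection{Ward identities}

\begin{theorem}\label{ward}
For all test functions $u,w$ and all $k\in\Z$,
\[
\bra L_{-k}u,w\ket=\bra u,L_kw\ket .
\]
\end{theorem}
\proof Since the form is Hermitian, we may suppose $k\geq0$. Let $v$ be $v_{-k}$ or $iv_{-k}$. This vector field is holomorphic on $\hC\setminus\{0\}$ and vanishes at $\infty$. For small $t$, and $\eta$ near the support of $u$, its flow maps ${\rm ext}(\eta)$ conformally onto ${\rm ext}(\phi_t\eta)$. By conformal invariance of CLE, it transports $\nu_\eta$ to $\nu_{\phi_t\eta}$.

Put $W(\eta')=\overline{w(\theta\eta')}$. Applying (\ref{change}) to the outer integral in (\ref{form}), we obtain
\[
\bra u,w\ket=\iint u(\phi_t\eta)\,W(\phi_t\eta')\,J_t(\eta)\;\nu_\eta(d\eta')\,\nu(d\eta).
\]
For small $t$ the integrand is supported in a fixed set of finite measure, by lemma \ref{bound}. Its $t$-derivative is bounded there, by (D1). So we may differentiate at $t=0$. Take half of the identity for $v_{-k}$ and subtract $i/2$ times the identity for $iv_{-k}$. Since $\Res_0(v_{-k}S_\eta)=-\sigma_{-k}$, the result is
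\begin{equation}\label{ward1}
\iint\big[(L_{-k}u)\,W+u\;\cL_{-k}W\big]\;\nu_\eta(d\eta')\,\nu(d\eta)=0 .
\end{equation}

Conjugation by $\theta$ sends the vector field $\lambda v_{-k}$ to $-\bar\lambda v_k$. Therefore
\[
D_{v_{-k}}W=-\overline{D_{v_k}w}\circ\theta,\qquad D_{iv_{-k}}W=\overline{D_{iv_k}w}\circ\theta,
\]
and so $\cL_{-k}W=-\overline{\cL_kw}\circ\theta$. As $\cL_k=L_k$ for $k\geq0$, equation (\ref{ward1}) is the assertion. \eproof

\subsection{Quantisation of the central charge}

\begin{theorem}\label{necessary}
If CLE$_\kappa$ is reflection positive, then $\kappa$ belongs to the set (\ref{list}).
\end{theorem}
\proof By truncation and dominated convergence, (\ref{RP}) holds for $X[u]$ and for $X[u]-\nu(u)$. Hence, for every test function $u$,
\begin{equation}\label{pos}
\bra u,u\ket\geq|\nu(u)|^2\geq0 .
\end{equation}

Fix a non-negative test function $u$ of $r$ and $R$ alone, with $\nu(u)=1$, and put
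\[
\alpha_j(s)=\bra u_s,L_0^ju_s\ket,\qquad j\geq0 .
\]
Each $\alpha_j$ is bounded, by (\ref{scaling}) and lemma \ref{bound}. By (\ref{L0}) and theorem \ref{ward}, $\alpha_j'=-4\alpha_{j+1}$. Thus
\begin{equation}\label{cesaro}
\lim_{T\to\infty}\frac1T\int_0^T\alpha_j(s)\,ds=0\qquad(j\geq1).
\end{equation}
On the other hand $\alpha_0(s)\geq1$ for all $s$, by (\ref{pos}) and scale invariance of $\nu$.

Let $Q$ be a linear combination of words $L_{-k_1}\cdots L_{-k_l}$ with all $k_i\geq1$ and a common degree $k_1+\cdots+k_l$. Let $Q^*$ be its formal adjoint. In $Q^*Q$, move the positive modes to the right of the others, and $L_0$ to the right of the negative modes. This uses only the relations of proposition \ref{comm}. It gives
\[
Q^*Q=h(L_0)+\sum A_-L_0^jA_+ .
\]
Here $h$ is a polynomial, and the sum is a finite linear combination. In each of its terms, $A_+$ is a word in positive modes of some degree $d\geq1$, and $A_-$ is a word in negative modes of the opposite degree. The same manipulations are valid in $M(c,0)$, so $h(0)$ is the Shapovalov square norm of $Q\Omega$.

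By theorem \ref{ward}, (\ref{scaling}) and lemma \ref{bound},
\[
\bra u_s,A_-L_0^jA_+u_s\ket=e^{-2ds}\,\big\bra(A_-^*u)_s,(L_0^jA_+u)_s\big\ket=O(e^{-2s}).
\]
Now average the inequality $0\leq\bra Qu_s,Qu_s\ket=\bra u_s,Q^*Qu_s\ket$ over $s\in[0,T]$. With (\ref{cesaro}), we get
\[
0\leq h(0)\,\frac1T\int_0^T\alpha_0(s)\,ds+o(1).
\]
Since $\alpha_0\geq1$, it follows that $h(0)\geq0$.

Different degrees are orthogonal in $M(c,0)$, so its Shapovalov form is positive semi-definite. Formula (\ref{charge}) gives $c\leq1$, with equality only at $\kappa=4$. The theorem now follows from (V). \eproof

\section{Heights and the dense regime}

From now on $B$ is the upper half-plane $\uH$ and $\theta(z)=\bar z$.

\subsection{Heights}

Let $G$ be one of the following graphs, with a positive eigenvector $\psi$ of its adjacency matrix and the corresponding eigenvalue $n$:
\begin{itemize}
\item the path $\{1,\ldots,m\}$, $m\geq2$, with $\psi_s=\sin\frac{\pi s}{m+1}$ and $n=2\cos\frac\pi{m+1}$;
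\item the cycle $\Z/4\Z$, with $\psi_s=1$ and $n=2$.
\end{itemize}
The value of $\kappa$ attached to $n$ in (F) is $\kappa'=4(m+1)/m$ in the first case and $\kappa'=4$ in the second. The Markov chain on $G$ with transition probabilities
\begin{equation}\label{chain}
p(s,s')=\frac{\psi_{s'}}{n\,\psi_s}\qquad(s'\mbox{ adjacent to }s)
\end{equation}
is reversible, with stationary law proportional to $\psi_s^2$.

The loops of a nested configuration are the edges of a tree, whose vertices are the spaces between the loops. On the lattice the vertices are the clusters. In a CLE, the loop $\gamma$ joins the vertex lying just inside $\gamma$ to the vertex lying just inside its parent.

Given the loops, we assign {\em heights} in $G$ to the vertices by the stationary chain (\ref{chain}) indexed by this tree. By reversibility, no root has to be chosen. The {\em label} of a loop is the edge of $G$ formed by the heights on its two sides. For the path, we denote the edge $\{r,r+1\}$ by the integer $r$.

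The following is the classical local representation of the loop weights \cite{Pa}.

\begin{lemma}\label{lattice}
Consider the infinite-volume model of subsection \ref{ssFK}, with heights. Let $F$ be a bounded function of the tiles above the real axis and of the heights at their corners. Then $\E[F\,\overline{F\circ\theta}]\geq0$.
\end{lemma}
\proof Work first in $\Lambda_N$, and fix the height $s_0$ of the unbounded cluster. By (\ref{chain}), the joint weight of tiles and heights is the product, over the loops entering $\Lambda_N$, of $\psi_{\rm in}/\psi_{\rm out}$. Here the indices are the heights just inside and just outside the loop.

Along a loop, the quarter circles centred inside it outnumber those centred outside it by four. So the weight is also a product over quarter circles. A quarter circle contributes $(\psi_s/\psi_{s'})^{1/4}$, where $s$ is the height at its centre and $s'$ is the height on the open diagonal of its tile. The quarter circles concerned are those in $\Lambda_N$, and those outside it that are centred at odd sites of $\p\Lambda_N$.

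Each factor, and each constraint on the heights, thus involves a single tile. The whole expression is symmetric under $\theta$. Given the heights on the real axis, the upper half and the reflected lower half are therefore independent and identically distributed. Hence $\E[F\,\overline{F\circ\theta}]$ is the mean of a squared modulus.

Averaging over $s_0$ with the stationary law preserves the inequality, and makes the heights stationary. In infinite volume all clusters are finite, so the part of the tree seen by a finite window is determined by finitely many tiles. We can therefore let $N\to\infty$ when $F$ depends on a finite window. The general case follows by approximation in $L^2$. \eproof

\subsection{The scaling limit}

Let $\Gamma'$ be a whole-plane CLE$_{\kappa'}$ with heights. For each label $e$, let $\cA_e$ be the set of non-constant subarcs of loops with label $e$ that are contained in $\uH$. Let $\cA$ be the $\sigma$-field generated by $\Gamma'_\uH$ and the sets $\cA_e$.

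\begin{theorem}\label{dense}
For every bounded $\cA$-measurable $F$, we have $\E[F\,\overline{F\circ\theta}]\geq0$. In particular, CLE$_{\kappa'}$ is reflection positive for $\kappa'=4$ and for $\kappa'=4(m+1)/m$, $m\geq2$.
\end{theorem}
\proof By (F) and Skorokhod's theorem, we may suppose that the lattice loops converge almost surely. We first extend this to the labels.

Take finitely many loops of $\Gamma'$. A loop that separates two of them has spherical diameter bounded below, so they span a finite subtree. The same bound holds for the lattice loops matched with them. The side of a loop $\gamma$ on which another loop $\gamma'$ lies is given by the winding number of $\gamma$ around a point of $\gamma'\setminus\gamma$. This number is stable under uniform convergence. For small mesh, the matched lattice loops therefore span the same subtree. The law of the labels depends only on this subtree, so the labelled configurations converge in law.

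Next we give generators of $\cA$ that are continuous under this convergence. They are of two kinds.
\begin{itemize}
\item The sums $\sum_\gamma U(\gamma)$. Here $U$ is bounded and continuous, and vanishes unless $\gamma$ lies in a given compact subset of $\uH$ and has diameter above a given positive number.
\item The variables $\min(\epsilon,d_e(\beta))$. Here $\beta$ is a polygonal path in $\uH$, and $d_e(\beta)$ is the infimum of the uniform distances, up to reparametrisation, from $\beta$ to subarcs of loops with label $e$. We take $\epsilon$ smaller than a quarter of both the diameter of $\beta$ and its distance to the real axis.
\end{itemize}
The first kind generates the $\sigma$-field of $\Gamma'_\uH$. The second kind determines $\cA_e$. Indeed, by local finiteness, a non-constant path in $\uH$ belongs to $\cA_e$ exactly when $d_e$ tends to $0$ along its polygonal approximations.

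On a fine lattice, each generator depends only on the upper half of the configuration. Lemma \ref{lattice} therefore passes to the limit for bounded continuous functions of finitely many generators. These functions are dense in $L^2(\cA)$. Since $\theta$ preserves the law, the form is continuous on $L^2$, and the theorem follows. \eproof

\section{The dilute regime}

Fix an integer $m\geq3$, and let
\[
\kappa=\frac{4m}{m+1},\qquad\kappa'=\frac{16}\kappa=\frac{4(m+1)}m .
\]
Heights take values in the path $\{1,\ldots,m\}$, and labels in $\{1,\ldots,m-1\}$.

\subsection{One process for two ensembles}

Put
\[
\rho_s=-2+\frac{2(s-1)}{m+1}\quad(1\leq s\leq m),\qquad\rho'_r=-\frac{2(r-1)}m\quad(1\leq r\leq m-1).
\]
Then $\rho_1=-2$, $\rho_m=\kappa-4$, $\rho'_1=0$ and $\rho'_{m-1}=\kappa'-6$. We define a process that repeatedly cuts a Jordan domain into regions. Each region has a state, $E_s$ or $O_r$, and is treated independently of the others.

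\begin{itemize}
\item In a region of state $E_s$, sample a BCLE$_\kappa(\rho_s)$. Its true regions get the state $O_s$ and its false regions the state $O_{s-1}$.
\item In a region of state $O_r$, sample a BCLE$_{\kappa'}(\rho'_r)$. Its true regions get the state $E_{r+1}$ and its false regions the state $E_r$.
\end{itemize}
The states $O_0$ and $O_m$ never occur, because $\rho_1$ and $\rho_m$ are the degenerate values. We start from a domain $D$ in state $E_1$, which passes unchanged to state $O_1$.

Two families of loops are read from this process. Consider three successive regions with states $E_s,O_r,E_{s'}$, where $s'\neq s$. The last region is a bubble of a loop of the BCLE$_{\kappa'}$ sampled in the middle one. Let $\Gamma'_D$ be the set of these loops. Such a loop has height $s$ outside and $s'$ inside, so its label is $r$. Likewise, for three successive regions with states $O_r,E_s,O_{r'}$, where $r'\neq r$, the last one is bounded by a simple loop. Let $\Gamma_D$ be the set of these loops.

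\begin{propo}\label{coupling}
The family $\Gamma_D$ is a nested CLE$_\kappa$ in $D$. The family $\Gamma'_D$ is a nested CLE$_{\kappa'}$ in $D$, and its heights follow the chain (\ref{chain}) started from $1$.
\end{propo}
\proof Direct substitution gives
\begin{align}
-\frac{\kappa'}4(\rho_s+2)&=\rho'_s,&\kappa'-4+\frac{\kappa'}4\rho_s&=\kappa'-6-\rho'_{s-1},\label{id1}\\
-\frac\kappa4(\rho'_r+2)&=\rho_{r+1},&\kappa-4+\frac\kappa4\rho'_r&=\kappa-6-\rho_r.\label{id2}
\end{align}

Start from a region of state $E_s$, and recall that exchanging true and false replaces $\rho'$ by $\kappa'-6-\rho'$. By (\ref{id1}), the next two steps of the process are one round of (B1) with $\rho=\rho_s$. The bubbles of the loops marked $\pm$ get the state $E_{s\pm1}$. The regions in which (B1) starts again get the state $E_s$. So the loops at which the height first leaves $s$ form a non-nested CLE$_{\kappa'}$. By (\ref{marks}), their marks are independent, with
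\[
P(+):P(-)=\sin\frac{\pi(m-s)}{m+1}:\sin\frac{\pi(s-1)}{m+1}=\psi_{s+1}:\psi_{s-1},
\]
where $\psi_0=\psi_{m+1}=0$. This is (\ref{chain}). Iterating in the bubbles proves the statement about $\Gamma'_D$.

Now start from a region of state $O_r$. By (\ref{id2}), the next two steps are one round of (B2) with $\rho'=\rho'_r$. The loops kept by (B2) enclose the regions of state $O_{r\pm1}$, and (B2) starts again in the regions of state $O_r$. Iterating proves the statement about $\Gamma_D$. \eproof

\subsection{Carpets and clusters}

Let $\ell$ be a loop of $\Gamma_D$, or $\ell=\p D$. Its {\em carpet} $K$ is the closed domain bounded by $\ell$, with the interiors of the next generation of loops of $\Gamma_D$ removed. The interior of $\ell$ is a region of some state $O_r$, and we say that $K$ has label $r$. A region {\em belongs} to $K$ if it is the interior of $\ell$, or arises from it without passing into a further loop of $\Gamma_D$.

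Every loop of $\Gamma'_D$ is produced in a region of state $O_r$ that belongs to some carpet $K$. The loop then has the label $r$ of $K$, and we call it a loop of $K$. It is contained in $K$, since each removed interior is disjoint from that region or lies in one of its subregions. For the same reason, $K$ contains the boundary of every region belonging to it.

Adjacent carpets have different labels, and the loops of $\Gamma_D$ are disjoint. Hence {\em distinct carpets with the same label are disjoint}.

A {\em cluster} is a maximal family of $\kappa'$-loops with a common label, in which any two are joined by a finite chain of intersecting loops. By the previous remark, the loops of a cluster are all loops of the same carpet. We now prove the converse. We suppose that $D$ is a bubble of a further loop $\gamma_0$ with label $1$, as will be the case in the application.

\begin{propo}\label{clusters}
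The loops of the carpet of $\p D$ all belong to the cluster of $\gamma_0$. For $\ell\in\Gamma_D$, the loops of the carpet of $\ell$ form a single cluster, and $\ell$ is the outer boundary of the closure of this cluster.
\end{propo}
\proof We begin with a topological remark.

\begin{itemize}
\item[(T)] Let $V$ be a region. Let $\cC$ be a family of loops in $\overline V$ whose union is connected and has $\p V$ in its closure. Let $\gamma\in\Gamma'_D$ be produced in $V$ or in a subregion, and suppose it has two points on $\p V$. Then $\gamma$ meets a loop of $\cC$.
\end{itemize}
Indeed, $\gamma$ contains no arc of $\p V$, because it contains no arc of the boundary of the region in which it was produced. So each of the two arcs of $\p V$ between the given points contains a point off $\gamma$. These two points lie in different components of $\overline V\setminus\gamma$, and the components are relatively open. The union of $\cC$ meets both components, so it meets $\gamma$.

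Next, let $V$ be a region of state $O_r$ obtained from a region $V_0$ by a non-degenerate BCLE$_\kappa$. By (B3), there is a chain-connected family $\cC(V)$ of loops with label $r$ to which (T) applies. One of its loops meets $\p V_0$, and hence has two points on $\p V_0$. The family lies in a single carpet with label $r$, and its closure contains $\p V$. So this is the carpet to which $V$ belongs.

Fix a carpet $K$, with label $r$ and outer boundary $\ell$. If $\ell=\p D$, let $\cC_K$ be the cluster of $\gamma_0$. Otherwise the interior of $\ell$ comes from a non-degenerate BCLE$_\kappa$, and we let $\cC_K$ be the cluster containing the corresponding family from (B3). Call a region $V$ belonging to $K$ {\em good} if $\cC_K$ contains every loop of $K$ that is produced in $V$ or in a subregion and has two points on $\p V$. We show by induction that all regions belonging to $K$ are good.

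The interior of $\ell$ is good. For $\ell=\p D$ this holds because $\p D\subset\gamma_0$, and otherwise it follows from (T).

Let $V$ be good, of state $O_r$. The loops of $\Gamma'_D$ produced in $V$ have two points on $\p V$, so they are in $\cC_K$. They cover the trace of the BCLE$_{\kappa'}$ in $V$. Hence the boundary of a region $V'$ cut out by this BCLE is contained in the union of these loops and $\p V$. A loop of $K$ with two points on $\p V'$ therefore meets one of these loops or has two points on $\p V$. In both cases it is in $\cC_K$. So $V'$ is good.

Let $V$ be good, of state $E_s$, and let $V'$ be one of the regions of state $O_r$ cut out in it. If the BCLE$_\kappa$ is degenerate, then $V'=V$. If not, $\cC(V')$ contains a loop of $K$ with two points on $\p V$, so $\cC(V')\subset\cC_K$. By (T), $V'$ is good.

This completes the induction. Every loop of $K$ has two points on the boundary of the region in which it is produced, so it lies in $\cC_K$. Finally, for $\ell\in\Gamma_D$ the closure of $\cC_K$ contains $\ell$ and is contained in $K$. Its outer boundary is therefore $\ell$. \eproof

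\subsection{Transfer of reflection positivity}

\begin{theorem}\label{dilute}
Let $\Gamma'$ be a whole-plane CLE$_{\kappa'}$ with heights. The outer boundaries of the closures of its bounded clusters form a whole-plane CLE$_\kappa$, denoted $\Gamma$. The family $\Gamma_\uH$ is $\cA$-measurable. Consequently, CLE$_\kappa$ is reflection positive for $\kappa=4m/(m+1)$, $m\geq3$.
\end{theorem}
\proof Let $D_t$ be the first bubble of $\Gamma'$ around $0$ that has height $1$ and conformal radius at most $t$. The loop $\gamma_0$ bounding it has label $1$. By (C2) and proposition \ref{coupling}, given $D_t$, the labelled loops inside it can be realised as the family $\Gamma'_{D_t}$ of our process.

The loops of $\Gamma_{D_t}$ do not touch $\p D_t$, so the clusters that they enclose are also clusters of $\Gamma'$. By proposition \ref{clusters}, the loops of $\Gamma$ contained in $D_t$ are exactly those of $\Gamma_{D_t}$. Given $D_t$, they form a nested CLE$_\kappa$. By scale invariance, the inradius of $D_t$ about $0$ tends to infinity in probability as $t\to\infty$. Hence $\Gamma$ is a whole-plane CLE$_\kappa$.

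A loop of $\Gamma$ lies in $\uH$ exactly when its cluster is relatively compact in $\uH$. To recognise these clusters, fix a label $r$ and group the arcs of $\cA_r$ into classes, using finite chains of intersecting arcs. Suppose the union of a class is relatively compact in $\uH$. Then none of its arcs is part of a loop that leaves $\uH$, since such an arc could be prolonged towards the real axis. So the class consists of the arcs of a complete cluster. Conversely, every cluster that is relatively compact in $\uH$ gives such a class. Thus $\Gamma_\uH$ is $\cA$-measurable.

The map $\Gamma'\mapsto\Gamma$ commutes with $\theta$. So (\ref{RP}) for $\Gamma$ is a special case of theorem \ref{dense}. \eproof

Theorems \ref{necessary}, \ref{dense} and \ref{dilute} together prove theorem \ref{main}.

\section{Discussion}

\subsection{Positive probabilities and positive norms}

All the measures CLE$_\kappa$ are positive, and the Ward identities of theorem \ref{ward} hold for all of them. It is only the comparison of a configuration with its mirror image that detects the unitary series. Outside the set (\ref{list}), the failure is already visible on sums over single loops. For $\kappa>6$ we have $c<0$, and the proof of theorem \ref{necessary} finds a negative norm with $Q=L_{-2}$.

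The values (\ref{list}) correspond to the loop weights $n=2\cos(\pi/k)$, $k\geq3$, and $n=2$. These are the values of Jones' index theorem \cite{Jo}, for which a graph with largest eigenvalue $n$ is available. Our necessity proof uses the Virasoro algebra, and our sufficiency proof uses these graphs. Each value $c<1$ other than $0$ is realised by two ensembles, and theorem \ref{dilute} constructs one from the other. When the heights $1$ and $3$ are read as two colours, the first generation of this construction is the continuum Edwards--Sokal coupling of \cite{MSW1,MSW2}.

\subsection{Lattice models}

Reflection positivity passes to scaling limits, as in the proof of theorem \ref{dense}. Suppose that a reflection positive lattice model has locally defined interfaces that converge to a whole-plane CLE$_\kappa$. Then theorem \ref{necessary} forces $\kappa$ into the set (\ref{list}), with no assumption about a lattice stress-energy tensor or the convergence of correlation functions.

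The topology matters here. Biskup \cite{Bi} showed that the random-cluster measure on a torus is not reflection positive unless $q$ is an integer. Lemma \ref{lattice} concerns the plane and a single mirror, where the heights are single-valued.

\subsection{Perspectives}

We leave two questions open. The first is to prove theorem \ref{dense} in the continuum, without (F). A Markov property of the labelled ensemble across a line would be a natural route. The second is to identify the Hilbert space obtained from (\ref{RP}). We expect it to be the sector of the $m$-th minimal model generated by the identity and the energy field, but we have not proved this.

\end{document}
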